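# Every knot-like complex is a summand of the Bar-Natan complex of a knot

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which complexes over $\mathbb Z[H]$ occur as direct summands of the reduced Bar-Natan complex of a knot. It follows that the Rasmussen invariants of all characteristics are linearly independent, that every differential in the Lee spectral sequence is nonzero for some knot, and that every finite abelian group occurs in the Khovanov homology of a knot. The construction extends Hayden's idea of interlocking compressing disks to an arbitrary bipartite pattern.

## 1. Introduction

Let $R=\mathbb Z[H]$, with $H$ in quantum degree $-2$. Let $BN(K)$ be the reduced Khovanov complex of a knot $K\subset S^3$ for the Frobenius algebra $A=R[x]/(x^2+Hx)$.

A *finite complex* will mean a bounded cochain complex of finitely generated free graded $R$-modules with even quantum degrees. It is *knot-like* if inverting $H$ makes it homotopy equivalent to $R[H^{-1}]$ in homological degree $0$. It is *torsion* if inverting $H$ makes it acyclic. The complex $BN(K)$ is knot-like, so each of its summands is knot-like or torsion. We prove that there is no other restriction.

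**Theorem 1.** *For every knot-like complex $C$ there are a knot $K$ and a torsion complex $T$ with a bigraded homotopy equivalence $BN(K)\simeq C\oplus T$.*

Every torsion complex $T'$ also occurs as a summand: take $C=R\oplus T'$. Write $s_c$ for the Rasmussen invariant in characteristic $c$.

**Corollary 2.**

1. *Let $n_0,n_2,n_3,n_5,\dots$ be even integers with $n_p=n_0$ for all but finitely many primes $p$. Some knot has $s_c=n_c$ for all $c$. In particular, the $s_c$ are linearly independent.*
2. *For every $n\ge1$, some knot has a nonzero differential $d_n$, of bidegree $(1,4n)$, in its rational Lee spectral sequence. Over every field, the $H$-torsion order of knots is unbounded.*
3. *Every finite abelian group is a direct summand of both the reduced and the unreduced integral Khovanov homology of some knot.*
4. *The smooth concordance group surjects onto Lewark's group $\mathcal G$ of knot-like complexes modulo local equivalence.*

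### Previous results

To my knowledge, the best earlier results were the following.

1. Lipshitz and Sarkar [LS] asked whether different characteristics always give different invariants. The inequality $s_p\ne s_0$ was known for a few small primes, by computer calculations of Seed (see [LS]), Lewark–Zibrowius [LZ] and Schütz [Sch].
2. Manolescu and Marengon [MM] disproved the Knight Move Conjecture with a knot having $d_2\neq0$. They asked whether $d_n$ can be nonzero for each $n\geq3$. Iltgen, Lewark and Marino [ILM] conjectured that the rational torsion order is unbounded; the largest value they knew was $3$.
3. Summands $\mathbb Z/2^k$ for $k\le23$ [MPSWY] and $\mathbb Z/p^k$ for $p\in\{3,5,7\}$ [MS] were known for links. Torsion of every prime order was predicted by a conjecture of Gorsky, Oblomkov and Rasmussen [GOR].
4. The group $\mathcal G$ is due to Lewark [Le]; see also [DLS]. Lipshitz [Li] recently constructed infinitely many independent homomorphisms $\mathcal G\to\mathbb Z$ beyond the $s_c$. By part 4, they all remain independent on knots.

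### The idea and its sources

Hayden [Hay] builds surfaces with two families of compressing disks that clasp one another. A tube used for one compression then cannot be recycled for another. By computer, he finds $H$-torsion of order two for their boundaries.

We let the disks clasp according to any bipartite graph, so that the possible simultaneous compressions are the independent sets of the graph. We also insert many full twists at each clasp. Following Rozansky [Ro] and Willis [Wi], this turns the Bar-Natan complex into a Hochschild complex in a range of degrees; see [HRW] for the relation with skein modules of surfaces. The impossibility of recycling becomes an inequality (Lemma 6), which splits off a combinatorial summand. We then show that these summands are universal.

Independence complexes of bipartite circle graphs appear in a different way in extreme Khovanov homology [GMS]. Our proofs use no computer calculation.

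### Proof of Corollary 2

We use the following standard facts [ILM, LMZ].

- Connected sum corresponds to tensor product. The two trefoils have summands $R$ generated in quantum degrees $\pm2$.
- The invariant $s_c$ is the degree of a generator of $H^*(BN(K)\otimes\mathbb F)/\text{torsion}$, where $\mathbb F$ is a field of characteristic $c$.
- Setting $H=0$ gives the reduced Khovanov complex.
- Up to a shift, the unreduced complex for $\mathbb Z[t,x]/(x^2-t)$ is obtained by the base change $H\mapsto 2x$.

For part 1, let $C_p$ be the two-term free resolution of $\langle a,b\mid Ha+pb\rangle$, with $\deg a=0$ and $\deg b=-2$. It is knot-like. Modulo torsion, its homology is generated by $b$ in characteristic $p$ and by $a$ otherwise. So some knot has $s_p=-2$ and all other $s_c=0$. Now take connected sums of these knots, trefoils and their mirrors.

For part 2, take $C=R\oplus[R\xrightarrow{H^{2n}}R]$. The Lee complex then has the summand $\mathbb Q[x]\xrightarrow{(4t)^n}\mathbb Q[x]$, which gives $d_n\ne0$.

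For part 3, take $C=R\oplus\bigoplus_i[R\xrightarrow{m_i}R]\otimes[R\xrightarrow{H^2}R]$. In both Khovanov theories $H^2$ becomes zero, so $\bigoplus_i\mathbb Z/m_i$ is a summand of the homology.

For part 4, the inclusion and projection in Theorem 1 become equivalences after inverting $H$. This is the definition of local equivalence. ∎

## 2. The combinatorial model

The *level* is half the quantum degree, and $D_t$ denotes the part of a graded complex $D$ in level $t$. Chains of dimension $i$ have homological degree $-i$.

Suppose a based complex of abelian groups has levels assigned to its basis, and its differential does not decrease levels. Its *Rees complex* is the free $R$-complex on that basis in which each matrix entry raising the level by $j$ is multiplied by $H^j$. Its part in level $t$ is the original subcomplex spanned by the basis elements of level $\geq t$.

Equivalences and retracts are taken in the derived category of graded $R$-modules. Between bounded above free complexes, morphisms are homotopy classes of chain maps. If one finite complex is a retract of another, it is a direct summand up to homotopy, with complement the cone of the inclusion.

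A *marked graph* $\Gamma$ is a finite simple bipartite graph with parts $U,W$, no isolated vertices, and an independent set $\Sigma$ of *special* vertices. The other vertices are *ordinary*.

Replace each edge by two parallel edges, and let $E$ be the resulting edge set. Regard each $e\in E$ as an interval, and form the cube
$$X=\prod_{e\in E}e .$$
A vertex $a$ of $X$ is a *state*. It labels each edge $e$ by one of its endpoints $a(e)$.

A vertex $v$ of $\Gamma$ is *active* on a face $c$ of $X$ if every coordinate $e\ni v$ is constantly $v$ on $c$. The set $I(c)$ of active vertices is independent. For each independent set $I$, the points at which all of $I$ is active form a nonempty face $F_I$.

Take exterior variables $\theta_v$ of homological degree $1$, for $v\in\Sigma$. Give $C_*(X)\otimes\Lambda[\theta_v]$ the differential $\partial+\sum_v\theta_v$, with Koszul signs. Divide by the subcomplex spanned by those $c\,\theta_J$ with $J\cap I(c)\ne\emptyset$. Let $\mathcal N(\Gamma)$ be the Rees complex of the quotient, where
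$$\operatorname{level}(c\,\theta_J)=|I(c)\setminus\Sigma|+|J| .$$

**Proposition A.** *Every knot-like complex is, up to a grading shift, a retract of some $\mathcal N(\Gamma)$.*

**Proposition B.** *Every $\mathcal N(\Gamma)$ is, up to a grading shift, a retract of $BN(K)$ for some knot $K$.*

These imply Theorem 1. They show that a shift of $C$ is a summand of some $BN(K)$. Inverting $H$ shows that the homological shift is zero and the complement is torsion. Connected sums with trefoils correct the quantum shift.

For a family $\mathcal S$ of independent sets that is closed under passing to independent supersets, put $X(\mathcal S)=\bigcup_{I\in\mathcal S}F_I$.

**Lemma 3.** *The space $X(\mathcal S)$ is naturally homotopy equivalent to the poset $\mathcal S$. If $\mathcal S\subset\mathcal S'$ and there is an order-preserving map $f:\mathcal S'\to\mathcal S$ with $f(I)\supset I$, then $X(\mathcal S)\to X(\mathcal S')$ is a homotopy equivalence.*

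*Proof.* Under the order-reversing map $c\mapsto I(c)$, the preimage of $\{I'\supset I\}$ is the face poset of $F_I$, which is contractible. Quillen's fiber lemma [Bj] gives the first claim. The map $f$ is a homotopy inverse to the inclusion of posets. ∎

**Example.** Take $\Gamma=K_{n,n}$ and $\Sigma=\emptyset$. This is complete interlocking. For $1\le t\le n$, the part of $X$ of level $\ge t$ has two contractible components. Hence $\mathcal N(\Gamma)\simeq R\oplus[R\xrightarrow{H^n}R]$. So Corollary 2(2) needs only Proposition B without special vertices.

## 3. Proof of Proposition A

Write $\operatorname{Ind}(G)$ for the simplicial complex of independent sets of a graph $G$. We use the *fold lemma* [En]: if $z\neq z'$ and every neighbor of $z$ is a neighbor of $z'$, then $\operatorname{Ind}(G-z')\to\operatorname{Ind}(G)$ is a homotopy equivalence. In particular, we may delete one of two *twins*, meaning vertices with the same neighbors.

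### Step 1. A filtered space

Shift $C$ so that its generators have nonnegative levels. Choose a large $r$, exceeding all these levels, and a map from $C$ to a copy of $R$ generated in level $r$ which is an equivalence after inverting $H$. Let $T$ be its cone. Then $T_r=\mathbb Z$, the complex $T_0$ is acyclic, and $T/(R\cdot T_r)$ is a shift of $C$.

Each $T_t$ is a direct sum of complexes $\mathbb Z$ and $\mathbb Z\xrightarrow{m}\mathbb Z$ with $m\neq0$. After a common homological shift, it is therefore the reduced cellular complex of a wedge of simply connected spheres and Moore spaces.

Every chain map between such complexes is induced by a cellular map. Its components are realized by degree maps on bottom cells, extended over top cells, or by maps that first pinch onto a top cell. Components can be added because the source is a suspension.

Realize the maps $H:T_{t+1}\to T_t$ in this way. Simplicial approximation and simplicial mapping cylinders give finite simplicial complexes
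$$S^{d-1}=Y_r\subset Y_{r-1}\subset\dots\subset Y_1\subsetneq Y_0,$$
with $Y_0$ acyclic. Their reduced Rees complex is a shift of $T$. To see this, note that any graded complex $D$ is equivalent to the cone of $H\otimes1-1\otimes H$ on $R\otimes_{\mathbb Z}D$. It is thus determined by the $D_t$ and the homotopy classes of the maps between them.

Put $Z_t=Y_t\cup\operatorname{Cone}(Y_r)$ and $Z=Z_0$. The reduced Rees complex of $(Z_t)$ is a shift of $C$. After barycentric subdivision, each $Z_t$ is a full subcomplex, and there is a closed $d$-simplex $\sigma_0$ in the interior of the ball $\operatorname{Cone}(Y_r)$.

### Step 2. A graph

Let $G$ have as $U$ the vertices of $Z$ and as $W$ the simplices of $Z$. Join $u$ to $\sigma$ when $u\notin\sigma$. The special vertices are $\sigma_0\in W$ and the vertices of $\sigma_0$ in $U$. They are independent. Since $\sigma_0$ is a maximal simplex,

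$$\text{every ordinary vertex has a special neighbor.}\tag{1}$$

Give $u\in U$ the *height* $\max\{t:u\in Z_t\}$, and give all of $W$ height $r$. For a set $J$ of special vertices and $t\le r$, obtain $G_t(J)$ by deleting the vertices of height $<t$ and the special vertices outside $J$. Define the finite complex
$$D_J(G)=\bigoplus_{t\le r}\widetilde C_*(\operatorname{Ind}G_t(J)),$$
where $H$ acts by inclusion.

For a bipartite graph with both parts nonempty, $\operatorname{Ind}$ is naturally equivalent to the suspension of the complex $\Delta$ of subsets of $U$ having a common non-neighbor in $W$; see [NR]. Indeed, $\operatorname{Ind}$ is the union of two contractible subcomplexes meeting in $\Delta$: the simplex on $U$, and the union of the stars of the vertices of $W$.

If $J$ consists of all special vertices, then $\Delta=Z_t$ for $G_t(J)$.

If $J$ is a proper subset and $t=0$, then $\Delta$ is homotopy equivalent to the complement in $Z$ of either a closed face of $\sigma_0$ or the interior of $\sigma_0$. Either complement has the homology of $Y_0$. Therefore:

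$$D_J(G)\text{ is a shift of }C\text{ for the full set }J,\text{ and is torsion otherwise.}\tag{2}$$

### Step 3. Replacing special vertices by blocks

Fix an integer $b\geq1$, to be chosen later. The following operation is a form of the simplicial wedge construction.

Replace a special vertex $v$ by a *block* of special vertices $v_1,\dots,v_b$. Replace each neighbor $z$ of $v$ by vertices $z_1,\dots,z_b$. Join $z_i$ to $v_i$ and to the former neighbors of $z$ other than $v$. Copies inherit heights.

Consider the independence complex when only some of the $v_i$ are retained.

- If none is retained, the $z_i$ are twins. We recover $\operatorname{Ind}(G-v)$.
- If $v_i$ is retained and $v_j$ is not, the fold lemma deletes each $z_i$ by comparison with $z_j$. Then $v_i$ is isolated, so the complex is contractible.
- If all are retained and $b\geq2$, the deletion of $v_b$ is contractible by the previous case. The link of $v_b$ is the same construction for $b-1$. By induction, the reduced chain complex is that of $\operatorname{Ind}(G)$ shifted by $b-1$.

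These identifications are compatible with deleting other special vertices and vertices of small height.

Perform the operation successively at each original special vertex. Call the result $G'$ and its special set $\Sigma$. It still satisfies (1). The complex $D_J(G')$ is acyclic unless $J$ is a union of blocks. In that case it is a homological shift of the corresponding complex for $G$.

### Step 4. Encoding heights

Put $\nu=r+|\Sigma|+1$. Replace each ordinary vertex of $G'$ by $\nu$ twins, called *heavy*. Add ordinary *light* vertices $\lambda_1,\dots,\lambda_r$ to $W$, joining $\lambda_i$ to the heavy vertices of $U$ of height $<i$. This defines the marked graph $\Gamma$. Write $\mathcal N=\mathcal N(\Gamma)$.

Let $\mathcal N'\subset\mathcal N$ be spanned by the $c\,\theta_J$ for which $I(c)$ contains a heavy vertex. We claim that $\mathcal N'_t$ is acyclic for $t\le\nu$.

Apply Lemma 3 to the map that adds all twins of the heavy vertices in an independent set. It applies both to all sets containing a heavy vertex and to those that also meet $J$. It shows that, for $t\le\nu$, the $\theta_J$-part of $\mathcal N'_t$ includes quasi-isomorphically into the same complex with no restriction on levels.

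With no restriction on levels, filter by $\dim c$. The piece belonging to $c$ is $\Lambda[\theta_v:v\in\Sigma\setminus I(c)]$, with differential $\sum\theta_v$. By (1) there is at least one variable, so this piece is acyclic. The claim follows.

The quotient $\mathcal N''=\mathcal N/\mathcal N'$ vanishes in levels $\ge\nu$. Hence the subcomplex $\bigoplus_{t\le\nu}\mathcal N_t$ maps quasi-isomorphically onto it. So $\mathcal N''$ is a retract of $\mathcal N$.

Let $\mathcal N''(J)$ be the $\theta_J$-part of $\mathcal N''$. In level $t+|J|$ it is a relative chain complex. The space is the locus where at least $t$ light vertices are active. The subspace is where, in addition, a heavy vertex or a vertex of $J$ is active. The complex is zero for $t>r$.

For $0\le t\le r$, an independent set with at least $t$ light vertices stays independent when $\lambda_1,\dots,\lambda_t$ are added. By Lemma 3 we may therefore intersect the pair with the contractible face $F=F_{\{\lambda_1,\dots,\lambda_t\}}$. The subspace is then covered by the faces $F\cap F_{\{v\}}$, with $v$ heavy or in $J$. Up to twins, the nerve of this cover is $\operatorname{Ind}G'_t(J)$. The nerve theorem [Bj] is compatible with the inclusions as $t$ varies. Thus, up to homological shift,
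$$\mathcal N''(J)\simeq D_J(G')\text{ raised by }|J|\text{ levels.}$$

In particular, the subcomplex $\mathcal N''(\Sigma)$ is a shift of $C$. The quotient by it is an iterated extension of acyclic complexes and shifts of the torsion complexes in (2). Relative to the copy of $C$, each of the latter has been lowered by at least $b$ levels.

For each of these finitely many torsion complexes $D$, the total cohomology of $\operatorname{Hom}_R(D,C)$ is finitely generated and killed by a power of $H$. It therefore occupies finitely many levels, independently of $b$. For large $b$, it follows that the connecting morphism
$$\mathcal N''/\mathcal N''(\Sigma)\longrightarrow\mathcal N''(\Sigma)[1]$$
vanishes. Then $\mathcal N''(\Sigma)$ is a retract of $\mathcal N''$, and hence of $\mathcal N$. ∎

## 4. Proof of Proposition B

We work in Bar-Natan's category of dotted cobordisms [BN] for the algebra $A$. Write $x_p$ for a dot at $p$. By neck cutting, a saddle followed by its reverse equals
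$$x_p+x_q+H,\tag{3}$$
where $p,q$ lie on the two strands involved. Consequently, sliding a dot through a crossing changes $x$ to $-H-x$, up to homotopy.

### 4.1. The knot

Draw $\Gamma$ in the plane with arbitrary crossings, and replace each edge by two close parallel edges. Thicken the result to a ribbon surface using the blackboard framing. Take two parallel copies of its boundary, an *inner* and an *outer* one.

Four strands run along each $e\in E$. Number them $1,2,3,4$ from left to right, looking from $U$ to $W$. Strands $2$ and $3$ are inner. Each *corner* between consecutive edges at a vertex contains one inner and one outer strand. A corner is *narrow* if it lies in the thin bigon between two parallel edges.

On each $e$, place a box across the four strands. Between the box and the $W$-end, insert the braid $\rho_e=(\sigma_1\sigma_2\sigma_3)^{\pm1}$. Choose the sign so that position $i$ goes to $i+1\pmod4$ on the left edge of each parallel pair, and to $i-1\pmod 4$ on the right edge.

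For now, let strands pass straight through the boxes. Along a parallel pair from $u$ to $w$, the inner strands at $u$ continue into the narrow corner at $w$. The outer strands at $w$ continue into the narrow corner at $u$. So each special vertex $v$ determines a sublink $L_v$, made of:

- the inner strands at $v$ if $v\in U$, or the outer strands at $v$ if $v\in W$;
- the strands in the narrow corners at the far ends of its edges.

These sublinks are disjoint because $\Sigma$ is independent. Let $L_0$ be the rest of the link.

An *arc* is a component of the link outside the boxes. Each arc passes through an even number of crossings. Indeed, crossing another edge contributes four, and an arc on the $W$-side traverses two braids $\rho_e$, each contributing one or three.

Make each of $L_0$ and the $L_v$ connected by attaching bands between its components. Each band runs over the diagram and carries a two-strand box. Add a half twist on either side of that box if necessary, so that every arc still passes through an even number of crossings. Put the base point at an end of an arc $\alpha_0$ of $L_0$.

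At each vertex $v$, choose a corner that is not narrow. Mark adjacent points on its two strands, lying on arcs $\alpha_v$ and $\beta_v$. For special $v$, name them so that $\alpha_v\subset L_v$. All the other arcs $\alpha_v,\beta_v$ lie in $L_0$. For special $v$, a small disk around the two marked points is called a *slot*.

Define $K_k$ by putting $k$ positive full twists in every box and, in every slot, joining the two strands by a band $Q=\sigma_1^{-3}$ with three half twists. This joins each $L_v$ to $L_0$, so $K_k$ is a knot.

Up to shifts, the complex of $Q$ is the usual two-strand twist complex
$$\bullet\xrightarrow{\,x_p+x_q+H\,}\bullet\xrightarrow{\,x_p-x_q\,}\bullet\xrightarrow{\text{ saddle }}\circ .\tag{4}$$
Here $\bullet$ is the original pair of strands, $p,q$ are the marked points, and $\circ$ is the other crossingless filling of the slot.

### 4.2. A bimodule

Let $\mathcal B_m$ be the category of crossingless matchings of $m$ points and dotted cobordisms [Kh]. Let $\mathcal B$ be the tensor product of these categories over all boxes.

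At the box of an edge from $u\in U$ to $w\in W$, label the matching $(14)(23)$ by $u$ and the matching $(12)(34)$ by $w$. The objects of $\mathcal B$ are then exactly the states. The module $\operatorname{Hom}(a,b)$ is a tensor product of copies of $A$, one for each component of a cobordism $s_{ab}$ made of saddles and identity sheets.

Let $D(a,b)$ be the diagram obtained by closing off the $U$-side of the boxes with $a$ and the $W$-side with $b$. Two-strand boxes are closed off in the unique way, and slots contain $\bullet$.

Retract the closed-off strands toward the vertices. The braid $\rho_e$ exchanges the two matchings. We obtain, at each vertex $v$, the boundary of a flat annulus cut once for each edge at $v$ not labeled $v$. Labels are read from $a$ for $v\in U$ and from $b$ for $v\in W$.

An annulus with $j\ge1$ cuts has $j$ boundary circles, and an uncut annulus has two. Hence $D(a,b)$ is an unlink with
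$$\#\{e:a(e)\in W\}+\#\{e:b(e)\in U\}+2|I(a)\cap U|+2|I(b)\cap W|\tag{5}$$
components. Filling a slot with $\circ$ makes one more cut, and still gives an unlink.

Let $M(a,b)$ be the homology of the reduced cube complex of $D(a,b)$, without orientation shifts. It is a $\mathcal B$-bimodule, covariant in $a$ and, by reversing cobordisms, contravariant in $b$. By the parity condition, dots at the two ends of an arc $\alpha$ act by the same operator $x_\alpha$.

**Lemma 4.** *All these unlink diagrams, with any fillings of the slots, have homology in one common homological degree. There are generators $1_{ab}$ such that:*

- *$M(a,b)$ is free on $1_{ab}$ over a tensor product of copies of $A$, one for each circle without the base point. The operator $x_\alpha$ is the variable of the circle containing $\alpha$, or zero for the base circle.*
- *A merging saddle at a box sends $1$ to $1$.*
- *A splitting saddle at a box sends $1$ to $(x_\alpha+x_\beta+H)1$, where $\alpha,\beta$ end at that box and lie on the two new circles.*

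*Proof.* For a single unlink diagram, concentration in one degree and the module structure follow from the crossingless case. Dots can be slid away from Reidemeister moves, and $x\mapsto-H-x$ is an automorphism of $A$. By parity, all arcs on one circle give the same operator.

Let $f$ be a merge and $g$ the reverse split. By (3), $gf\neq0$ on homology. So the two homological degrees agree.

At a box, write $f(1)=\mu\cdot1$ and $g(1)=\mu'\cdot1$, with $\mu,\mu'$ homogeneous polynomials in $H$ and the dots. Then $\mu\mu'\cdot1=(x_\alpha+x_\beta+H)1$, so one of $\mu,\mu'$ is $\pm1$. The map $g$ is not onto, by rank. Thus $\mu=\pm1$, and $f,g$ are as claimed up to a common sign.

Saddles at different places commute. Their composites are nonzero, as one sees by setting all dots to zero. The signs therefore form a $1$-cocycle on the cube $X\times X$. It is a coboundary, so changing the signs of the generators removes it. ∎

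Normalize this common homological degree to be zero. Saddles have quantum degree $-1$, so the quantum degree of $1_{ab}$ is (5) plus a constant. We normalize the constant to be $-|E|$. Put
$$y_v=x_{\alpha_v}+x_{\beta_v}+H,\qquad \delta_v=x_{\alpha_v}-x_{\beta_v}.$$
Then $\delta_vy_v=0$ on $M$.

Inserting (4) in all slots and taking the homology of each filling gives a bounded complex of bimodules $M^Q$. The two marked points of a slot are separated from the boxes by numbers of crossings of the same parity. So the first two maps in (4) act as $(y_v,\delta_v)$ or as $(-y_v,-\delta_v)$. These give isomorphic complexes, and we use the first.

### 4.3. Full twists and the Hochschild complex

The Hochschild complex $CH(M)$ has, in degree $-n$, the module
$$\bigoplus_{\tau=(a_0,\dots,a_n)}M(a_0,a_n)\otimes\operatorname{Hom}(a_0,a_1)\otimes\dots\otimes\operatorname{Hom}(a_{n-1},a_n).$$
Its differential is the alternating sum of the face maps. The $i$th face map deletes $a_i$ by composing, or by acting on $M$ when $i=0$ or $i=n$. For $M^Q$ we take the total complex.

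The next lemma is a version of the approximation of Rozansky and Willis. We prove it over $R$.

**Lemma 5.** *If a finite complex is a retract of $CH(M^Q)$, then a shift of it is a retract of $BN(K_k)$ for all large even $k$.*

*Proof.* For $m\in\{0,2,4\}$, let $\mathcal T_m$ be the complex of the positive full twist, with half the strands oriented each way. There are $m^2/2$ negative crossings, so the identity resolution lies in degree $-m^2/2$. Every other resolution has fewer than $m$ through-strands and lies in degree at most $m(m-1)-m^2/2\le4$.

A crossingless tangle $D$ with $j$ through-strands factors through $j$ points as $D'D''$. Pulling cups through the twist gives $\mathcal T_mD\simeq D'\mathcal T_jD''$. Call $D$ *split* if $j=0$.

Apply this term by term to a bounded complex, regarded as an iterated cone. Split terms are unchanged. A non-split term in degree $i$ is replaced by a copy of itself in degree $\le i-2$, and by terms with fewer through-strands in degrees $\le i+4$. The number of through-strands can drop at most twice. Therefore $\mathcal T_m^k$ is equivalent to a complex $\mathcal C$ supported in degrees $\le8$, whose terms in degrees $\ge7-2k$ are all split.

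Composition with $\mathcal T_m$ is an equivalence of homotopy categories, and $\mathcal T_ma\simeq a$ for each matching $a$. It thus induces a graded automorphism $\Phi$ of $\mathcal B_m$ that fixes objects. It fixes dots, because each strand meets an even number of crossings. It fixes saddles up to sign, because a saddle generates the morphism group in its degree. Hence $\Phi^2=1$.

For even $k$, it follows that the complex of bimodules $(a,b)\mapsto\operatorname{Hom}(a,\mathcal Cb)$ has cohomology only in degree $0$, equal to the identity bimodule. Split tangles give representable projective bimodules. By neck cutting, cobordisms between split tangles correspond exactly to bimodule maps.

Keep the part of $\mathcal C$ in degrees $\ge7-2k$, and add projectives in lower degrees to kill the extra cohomology. This gives a complex $\mathcal P$ of projective bimodules, supported in degrees $\le8$ and equivalent to the identity bimodule.

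Insert $\mathcal P$ in every box. That is, tensor with the chain-level bimodule of the outside diagram, using (4) in the slots. We obtain a bounded above free complex. By Lemma 4 and truncation, the outside functor is quasi-isomorphic to its homology. Also, the tensor product of the $\mathcal P$ is equivalent to the bar resolution of $\mathcal B$. So the resulting complex is equivalent to $CH(M^Q)$.

Inserting $\mathcal C$ instead gives a shift of $BN(K_k)$. The two complexes agree in degrees $\ge k_0-2k$, where $k_0$ is independent of $k$. Chain maps to and from a fixed finite complex involve only a fixed range of degrees. So the retraction transfers when $k$ is large. ∎

### 4.4. Tubes cannot be recycled

For $\tau=(a_0,\dots,a_n)$, put
$$e_\tau=1_{a_0a_n}\otimes s_{a_0a_1}\otimes\dots\otimes s_{a_{n-1}a_n}.$$
Let $\omega(\tau)$ be its level, and let $c(\tau)$ be the smallest face of $X$ containing all the $a_i$.

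**Lemma 6.** $\omega(\tau)\le|I(c(\tau))|$.

*Proof.* Let $n_+$ count the pairs $(e,i)$ for which the label of $e$ changes from $U$ to $W$ at step $i$. Let $n_-$ count the opposite changes. Put $V=(I(a_0)\cap U)\cup(I(a_n)\cap W)$.

By (5), $1_{a_0a_n}$ has quantum degree $n_--n_++2|V|$. There are $n_++n_-$ saddles in $e_\tau$, so
$$\omega(\tau)=|V|-n_+ .$$

The set $I(c(\tau))\subset V$ consists of the vertices active in every $a_i$. It suffices to assign to the remaining vertices of $V$ distinct edges whose labels change from $U$ to $W$ at some step.

Each such vertex $v$ is incident to an edge of this kind. If $v$ has no neighbor in $V$, choose any one. If $v$ has a neighbor in $V$, both parallel edges joining them start with label in $U$ and end with label in $W$. Choose the left one if $v\in U$ and the right one if $v\in W$. No edge is chosen twice. ∎

### 4.5. Maps into and out of the Hochschild complex

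Let $P$ be the polynomial ring over $R$ on the variables $x_\alpha$, for the arcs $\alpha\ne\alpha_0$ of $L_0$. Put $x_{\alpha_0}=0$. For ordinary $v$ we have $y_v\in P$. For special $v$, adjoin a variable $\delta_v$ and put $y_v=\delta_v+2x_{\beta_v}+H$.

For a face $c$, define
$$P_c=P[\delta_v:v\in\Sigma]\big/\big(\delta_vy_v\text{ for }v\in\Sigma,\ \ \delta_v\text{ for }v\in\Sigma\setminus I(c)\big).$$
This is a free $P$-module of finite rank. Let $\mathcal K=\bigoplus_cP_c\cdot c$, with $c$ in level $|I(c)|$ and
$$dc=\sum_{c'}[c:c']\prod_{v\in I(c')\setminus I(c)}y_v\cdot c' .\tag{6}$$
Here $[c:c']$ are the cubical incidence numbers. The differential is well defined because $\delta_vy_v=0$. Put $\overline{\mathcal K}=\mathcal K\otimes_PR$, where all the variables of $P$ map to zero.

**Lemma 7.** *There are graded chain maps*
$$\mathcal K\xrightarrow{\ \iota\ }CH(M)\xrightarrow{\ \pi\ }\overline{\mathcal K},$$
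*linear over $P$ and the $\delta_v$, whose composite is the quotient map. The map $\pi$ kills every tensor carrying a dot on $L_0$ in any factor.*

*Proof.* **The map $\iota$.** Let $c$ have free coordinates $e_1,\dots,e_n$. Each ordering of them gives a path $\tau$ of states in $c$, which starts with all free labels in $W$ and changes them to $U$ one at a time. Let $\iota(c)$ be the sum of these $e_\tau$, with the signs of the orderings.

All these terms involve the same unlink, in which the annulus at $v$ is uncut exactly when $v\in I(c)$. If it is cut, then $\alpha_v$ and $\beta_v$ lie on the same circle, so $\delta_v\iota(c)=0$. Thus $\iota$ is well defined on $P_c\cdot c$.

In $d\iota(c)$, the interior faces cancel in pairs. The first and last faces each undo one cut. This is a merge, unless it undoes the last cut at some $v$. In that case it is a split, with factor $y_v$. Lemma 4 therefore gives exactly (6).

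**The target of $\pi$.** For $J\subset\Sigma$, let $\epsilon_J$ send dots on $L_v$ to $-H$ for $v\in J$, and all other dots to $0$. Then $\epsilon_J(y_v)$ is $0$ for $v\in J$ and $H$ otherwise.

Let $\mathcal R_J$ be the Rees complex of $C_*(F_J)$, with levels $|I(c)|$. The maps $fc\mapsto\epsilon_J(f)c$ for $c\subset F_J$, and $fc\mapsto0$ otherwise, embed $\overline{\mathcal K}$ as a subcomplex of $\bigoplus_J\mathcal R_J$. We define $\pi$ by its components $\pi_J$.

**Definition of $\pi_J$.** By acyclic carriers, there is a chain map $\varphi$ from the ordered simplicial chains on the set of states to $C_*(X)$ that fixes states and has the form
$$\varphi(\tau)=\sum_{c\subset c(\tau)}n(\tau,c)\,c .$$
For a polynomial $f$ in $H$ and the dots, put
$$\pi_J(fe_\tau)=\epsilon_J(f)\sum_cn(\tau,c)\,H^{|I(c)|-\omega(\tau)}\,c\qquad\text{if }c(\tau)\subset F_J,$$
and put $\pi_J(fe_\tau)=0$ otherwise. The exponents are nonnegative by Lemma 6.

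To see that this is well defined, let $v$ be special. The only four-strand boxes that $L_v$ meets are those of the edges at $v$. At such a box, the matching labeled $v$ pairs $L_v$ with $L_v$ and $L_0$ with $L_0$. The other matching pairs $L_v$ with $L_0$. So if $c(\tau)\subset F_J$, then $\epsilon_J$ assigns a single root of $x^2+Hx$ to each circle and to each cobordism component in $e_\tau$.

**$\pi_J$ is a chain map.** Suppose first that $c(\tau)\subset F_J$. All saddles then occur at edges not incident to $J$. So every factor (3) created by a face map evaluates to $H$. After evaluation, the face map to $\tau'$ is $e_\tau\mapsto H^{\omega(\tau')-\omega(\tau)}e_{\tau'}$. The claim follows because $\varphi$ is a chain map.

Now suppose that $c(\tau)\not\subset F_J$, but that deleting $a_i$ gives a tuple in $F_J$. Then $a_i$ matches a point $p\in L_v$, for some $v\in J$, with a point $q\in L_0$. The face map composes through $a_i$, so its image is annihilated by $x_p-x_q$ acting in the relevant tensor factor. Since $\epsilon_J(x_p-x_q)=-H$ is not a zero divisor, this image evaluates to zero, as required.

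**$\pi$ lands in $\overline{\mathcal K}$.** Fix $c\subset c(\tau)$, and let $S$ be the set of special vertices in $I(c)\setminus I(c(\tau))$. Obtain $\bar f$ from $f$ by sending dots on $L_v$ to $\delta_v$ and dots on $L_0$ to zero. The coefficients of $c$ in the $\pi_J(fe_\tau)$, for $J\subset I(c)\cap\Sigma$, are the evaluations of the single element
$$n(\tau,c)\,\bar f\;H^{|I(c)|-|S|-\omega(\tau)}\prod_{v\in S}y_v .$$
The exponent is at least $|I(c(\tau))|-\omega(\tau)\ge0$.

**The composite.** Each path $\tau$ in $\iota(c)$ has $c(\tau)=c$ and $\omega(\tau)=|I(c)|$. Applying $\varphi$ to the signed sum of these paths defines a chain endomorphism of $C_*(X)$. It fixes vertices and sends each face to a multiple of itself, so it is the identity by induction on dimension. Hence $\pi\iota(c)=c$. The remaining assertions are immediate from the formula for $\pi_J$. ∎

### 4.6. The retraction

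We first remove the polynomial variables. Let $z$ be the dot on a strand of a box, and suppose this strand joins arcs $\alpha$ and $\beta$. Define
$$\xi_z(m\otimes f_1\otimes\dots\otimes f_n)=\sum_{i=0}^n(-1)^i\,m\otimes f_1\otimes\dots\otimes f_i\otimes z\otimes f_{i+1}\otimes\dots\otimes f_n .$$
Since $z$ is central in $\mathcal B$, we have $d\xi_z+\xi_zd=\pm(x_\alpha-x_\beta)$. The operator $\xi_z$ commutes with all dots on $M$. If the strand belongs to $L_0$, then $\pi\xi_z=0$.

The sublink $L_0$ is connected and $x_{\alpha_0}=0$. Summing these operators along $L_0$, with signs, gives a null-homotopy $h_\alpha$ of each variable $x_\alpha$ of $P$. It is linear over $P$ and the $\delta_v$, and satisfies $\pi h_\alpha=0$.

Any chain map $f$ into $CH(M)$ with this linearity extends over the cone of $x_\alpha$, by using $h_\alpha f$ on the new summand. Extend $\iota$ in this way, one variable at a time. Writing $\operatorname{Kos}$ for the Koszul resolution of $R$ over $P$, we obtain
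$$\operatorname{Kos}\otimes_P\mathcal K\longrightarrow CH(M)\xrightarrow{\ \pi\ }\overline{\mathcal K}.\tag{7}$$
Since $\pi h_\alpha=0$, the composite is the augmentation. It is a quasi-isomorphism because $\mathcal K$ is bounded and free over $P$.

If $\Sigma=\emptyset$, then $\overline{\mathcal K}=\mathcal N(\Gamma)$ and $M^Q=M$, so Lemma 5 finishes the proof.

In general, let $D$ be a complex with commuting operators $\delta_v,y_v$ satisfying $\delta_vy_v=0$, for $v\in\Sigma$. Define
$$D^\theta=\Big(D\otimes\Lambda[\theta_v],\ d+\sum_vy_v\theta_v\Big),\qquad D^\flat=\bigoplus_{J\subset\Sigma}\Big(\bigcap_{v\in J}\ker\delta_v\Big)\theta_J .$$
Then $D^\flat$ is a subcomplex of $D^\theta$.

Keeping the first two terms of (4) in each slot makes $CH(M)^\theta$ a quotient complex of $CH(M^Q)$. The second map in (4) is $\delta_v$, so $CH(M)^\flat$ is a subcomplex of $CH(M^Q)$. Hence (7) gives chain maps
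$$\operatorname{Kos}\otimes_P\mathcal K^\flat\longrightarrow CH(M^Q)\longrightarrow\overline{\mathcal K}^{\,\theta}.\tag{8}$$

In $P[\delta_v]/(\delta_vy_v)$, the kernel of $\delta_v$ is the free summand $Py_v$. So $\mathcal K^\flat$ is free over $P$, and $\mathcal K^\flat\otimes_PR=\overline{\mathcal K}^{\,\flat}$. The composite (8) is therefore a quasi-isomorphism onto the subcomplex $\overline{\mathcal K}^{\,\flat}$.

Finally, define $\kappa:\overline{\mathcal K}^{\,\theta}\to\mathcal N(\Gamma)$ as follows. Expand $f$ in the basis of squarefree monomials in the $\delta_v$, and let $f_{\rm top}\in R$ be the coefficient of $\prod_{v\in\Sigma\cap I(c)}\delta_v$. Put
$$\kappa(f\,c\,\theta_J)=f_{\rm top}\,c\,\theta_J,$$
which is zero if $J$ meets $I(c)$.

The map $\kappa$ preserves levels. It is a chain map for two reasons. When $v$ is ordinary or inactive, $y_v$ acts as $H$. When a special vertex $v$ becomes active, the factor $y_v=\delta_v+H$ has $\delta_v$-coefficient $1$.

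We claim that $\kappa$ restricts to a quasi-isomorphism on $\overline{\mathcal K}^{\,\flat}$. Filter by $\dim c$. The piece belonging to $c$ is a tensor product over $v\in\Sigma$.

- For inactive $v$, the factor is $R\xrightarrow{H}R\theta_v$, and $\kappa$ is the identity on it.
- For active $v$, the factor is
$$R[\delta_v]/(\delta_v^2+H\delta_v)\xrightarrow{\ \delta_v+H\ }R(\delta_v+H)\theta_v .$$
This map is onto with kernel $R\delta_v$, and $\kappa$ maps the kernel isomorphically to $R$.

This proves the claim. Composing (8) with $\kappa$ gives a quasi-isomorphism to $\mathcal N(\Gamma)$ that factors through $CH(M^Q)$. So $\mathcal N(\Gamma)$ is a retract of $CH(M^Q)$. Lemma 5 now proves Proposition B, and with it Theorem 1. ∎
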